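\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\PP}{{\cal P}}
\newcommand{\RR}{{\cal R}}
\newcommand{\OO}{{\cal O}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\pf}{\noindent{\bf \underline{Proof.}}\ }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\begin{center}
{\LARGE Almost All Weight Systems of Given\\[4pt] Loop Order Come from Lie Algebras}

\bigskip
Claude. Autonomous unpublished manuscript

\bigskip
{\bf Abstract}
\end{center}
{\small
For every $g\ge2$ we determine the asymptotic number of primitive Vassiliev
invariants with $g$ loops and $u$ legs, as $u\to\infty$ through even values.
The answer is a sum over the root systems of type $A$, $D$, $E$ and rank $g$,
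which we derive from the IHX relation alone. It follows that the simply-laced
Lie algebras account for all of these invariants except a proportion $O(1/u)$.
}

\section{Introduction}

Rational finite type invariants of knots \cite{Ko,BN} and of integral homology
three-spheres \cite{LMO,Le} are classified by weight systems, that is, by
functions on unitrivalent graphs satisfying the AS and IHX relations. The
standard examples are obtained by substituting a Lie algebra into the graph.
For instance, Kricker and Spence \cite{KS} showed that Ohtsuki's invariants are
of finite type and that their weight systems are those of $sl_2$.

Two questions are as old as this classification: how many weight systems are
there, and how many of them come from Lie algebras? Bar-Natan \cite{BN}
conjectured that all of them do. This holds for knots up to degree twelve
\cite{Kn}, but Vogel \cite{Vo} found diagrams of higher degree which no
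semisimple Lie superalgebra detects. His examples leave open whether Lie
algebras give most of the theory or a small part of it.

Let $\PP_{g,u}$ be the rational vector space of connected Jacobi diagrams with
first Betti number $g$ and $u$ legs, modulo AS and IHX. For $u>0$ its dual is
the $g$-loop part of the space of primitive Vassiliev invariants of degree
$g+u-1$. These spaces are known for $g\le3$ \cite{Da,MO}, and Kuperberg
\cite{Ku} has recently proved that $\PP_{4,u}=0$ for odd $u$. For general $g$,
Dasbach \cite{Da} obtained lower bounds from $gl_N$. As far as we know, no
matching upper bound has been found for any $g\ge4$.

Here we answer both questions asymptotically in $u$, for every $g\ge2$. We show
that for even $u$
\begin{equation}\label{count}
\dim\PP_{g,u}=\Big(\sum_R\frac2{|\Aut R|}\Big)\frac{u^{g-1}}{(g-1)!}+O(u^{g-2}),
\end{equation}
where $R$ runs over the irreducible simply-laced root systems of rank $g$, and
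that $\dim\PP_{g,u}=O(u^{g-2})$ for odd $u$. We also show that the Lie
algebraic weight systems span a subspace of codimension $O(u^{g-2})$ in
$\PP_{g,u}^*$. Thus Bar-Natan's conjecture is asymptotically true at each loop
order. The classical algebras suffice except when $g=6,7,8$, where $E_g$
contributes a positive proportion.

Following \cite{GR,MO,Ku} we treat legs as a coefficient system on trivalent
graphs. We then invert certain operators which are almost invertible for large
$u$, and solve the IHX relation exactly. The first step, a reduction to graphs
with a tadpole, is related to March\'e's trees of wheels \cite{Ma} and to the
vanishing lemmas of \cite{Ku}. Root lattices in which the edges of a graph are
roots have appeared in work of Alexeev and Brunyate \cite{AB} on the Torelli
map. One of our estimates uses a $p$-adic method of Fu \cite{Fu}, which builds
on \cite{AW}.

\section{The Counting Argument}

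Let $L$ be a free abelian group of rank $g\ge1$, and put $G=GL(L)$. A {\it marked
graph} is a connected, vertex-oriented trivalent graph $\Gamma$ (a circle if
$g=1$) with an isomorphism $H^1(\Gamma;\Z)\cong L$. Each oriented edge has a
{\it class} in $L$. The classes entering a vertex sum to zero, and the edges of
class zero are the bridges. Let $M$ be the $\Q[G]$-module spanned by marked
graphs, modulo AS and IHX. A {\it weight system with values in} a
$\Q[G]$-module $V$ is a $G$-map $W:M\to V$.

By IHX, a graph with a leg attached to an oriented edge depends only on the
class of that edge, and depends on it linearly. In this way $\PP_{g,u}$ is
identified with the coinvariants $(M\otimes S^uL)_G$ (see \cite[Section 3.1]{Ku}).
So $\PP_{g,u}^*$ is the space of weight systems with values in the space $V_u$ of
homogeneous polynomial functions of degree $u$ on $L$.

A {\it root structure} $R$ on $L$ is a positive definite even form
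$\langle\,,\rangle$ whose vectors of norm $2$, the roots, generate $L$ and form an
irreducible root system. Let $\g_R=\h\oplus\bigoplus\g_\alpha$ be the
corresponding $L$-graded simple Lie algebra, with the invariant metric extending
the form. Define $z_R(\Gamma)\in\Q$ by substituting $\g_R$ into $\Gamma$ and
inserting, on each edge of class $a$, the projector onto the part of degree $a$.
The projector on the middle edge of an IHX relation is redundant, so $z_R$
satisfies AS and IHX. It vanishes unless all non-zero edge classes are roots,
and for given $\Gamma$ this leaves finitely many $R$. If every edge class is a
root, then $z_R(\Gamma)=\pm1$.

Any equivariant function $f$ from root structures to $V$ therefore gives a
weight system
\[
W_f(\Gamma)=\sum_Rz_R(\Gamma)f(R).
\]
Such functions form the space $\bigoplus_RV^{\Aut R}$, with one summand for each
type of rank $g$.

We need two more pieces of notation. For a direct summand $L_0\subset L$, let
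$U(L_0)\subset G$ be the abelian group of elements acting trivially on $L_0$ and
on $L/L_0$. A {\it square} in a lattice $J$ of rank three is a set
$\{\pm a,\pm b,\pm c,\pm d\}$, where $a,b,c$ is a basis and $a+b+c+d=0$. Each
root structure on $J$ has type $A_3$ and contains three squares. Each square lies
in three root structures, obtained by adjoining two of $\pm(a+b)$, $\pm(a+c)$,
$\pm(a+d)$.

\begin{defn}\label{generic}
A $\Q[G]$-module $V$ is {\em generic} if the following hold.

(i) For every summand $L_0$, each non-zero element of $\Q[U(L_0)]$ acts
invertibly on $V$.

(ii) Suppose that $g\ge5$, that $L=J\oplus J'$ with $J$ of rank three, and that
$k\ge0$. Let $\psi$ be a $GL(J)$-equivariant function from squares in $J$ to
$V\otimes(J^*)^{\otimes k}$, whose sum over the three squares of each root
structure is zero. Then $\psi=0$.
\end{defn}

If $V$ is generic and $L=L_1\oplus L_2$, then $V$ and $L_1^*\otimes V$ are generic
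for $GL(L_1)$. (For (i), use the fact that the groups concerned act unipotently
on $L_1^*$.) The space of weight systems for $L_2$ with values in $V$ is also
generic for $GL(L_1)$, since the two actions commute.

Our count rests on the next two results, which are proved in Sections 3 and 4.

\begin{theorem}\label{ADE}
If $V$ is generic, then every weight system with values in $V$ equals $W_f$ for
a unique $f$.
\end{theorem}

\begin{theorem}\label{almost}
Let $g\ge2$ and $V=V_u$. The kernel of each element in (i), and the space of
functions $\psi$ in (ii) for each $k$, have dimension $O(u^{g-2})$.
\end{theorem}

They combine to give the main theorem.

\begin{theorem}\label{main}
For $g\ge2$, the kernel and cokernel of
\[
\bigoplus_RV_u^{\Aut R}\longrightarrow\PP_{g,u}^*,\qquad f\mapsto W_f,
\]
have dimension $O(u^{g-2})$.
\end{theorem}

\pf
Call a sequence of linear maps, indexed by $u$, {\it negligible} if its ranks
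are $O(u^{g-2})$. Let $\RR$ be the quotient of $\prod_u\End(V_u)$ by the ideal of
negligible sequences, with $G$ acting by left multiplication. A sequence of maps
with kernels of dimension $O(u^{g-2})$ has a left inverse modulo negligible
sequences, and a two-sided one if the maps are endomorphisms. Hence $\RR$ is
generic, by Theorem \ref{almost}.

There are finitely many trivalent graphs with $g$ loops, so $M$ is finitely
presented over $\Q[G]$. We thus have a complex
\[
C(V):\qquad0\to\bigoplus_RV^{\Aut R}\to V^m\to V^n,
\]
defined by matrices over $\Q[G]$, in which the kernel of the last map is the
space of weight systems. By Theorem \ref{ADE}, $C(\RR)$ is exact. As the groups
$\Aut R$ are finite, an element of $C(\RR)$ is a sequence of linear maps
$V_u\to C(V_u)$, modulo negligible sequences.

Let $h_u$ be the dimension of either homology group of $C(V_u)$. Map $V_u$ into
the cycles so that the induced map to homology has rank $\min(h_u,\dim V_u)$.
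This defines a cycle of $C(\RR)$, which must be a boundary. So
$\min(h_u,\dim V_u)=O(u^{g-2})$. Since $\dim V_u$ grows like $u^{g-1}$, we get
$h_u=O(u^{g-2})$.
\eop

Each $\Aut R$ contains $-1$, so $V_u^{\Aut R}=0$ for odd $u$. A non-scalar element
of finite order has trace $O(u^{g-2})$ on $V_u$, and averaging traces gives
eqn.~(\ref{count}) for even $u$.

\section{Proof of Theorem \ref{ADE}}

We use induction on $g$. For $g=1$ we have $M=\Q$, the only root structure is
$A_1$, and the claim is clear. Let $g\ge2$, assume the theorem in smaller ranks,
and fix a weight system $W$ with values in a generic $V$. The plan is to regard a
cycle of the graph as a Wilson loop, to expand $W$ in representations placed on
that loop, and then to compare different cycles.

Let $H\subset L$ be a summand of rank $g-1$, and let $Y\subset L$ be the coset of a
generator of $L/H$. For $a\in H$, write $t^a\in U(H)$ for the map sending each
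$y\in Y$ to $y+a$. An {\it $H$-graph} is a marked graph in which the edges with
class outside $H$ form an embedded cycle, the {\it Wilson loop}, oriented so that
their classes lie in $Y$. Every embedded cycle in a marked graph is a Wilson
loop, with $H$ its annihilator. We call the half-edges attached to the loop its
{\it legs}, and say that the $H$-graph is {\it reduced} if they are all bridges.
A cycle with one leg is a {\it tadpole}.

\begin{lemma}\label{rotate}
(a) A $U(H)$-equivariant function from $H$-graphs to $V$ which satisfies STU and
vanishes on reduced $H$-graphs is zero.

(b) If $W$ vanishes on all graphs with a tadpole, then $W=0$.
\end{lemma}

\pf
Suppose that a leg of the Wilson loop of $\Gamma$ has class $a\ne0$. Carry it once
round the loop, past each of the other legs. We return to the same graph, but with
the classes of the Wilson edges shifted by $\pm a$. By STU,
$(t^{\pm a}-1)\Gamma$ is therefore a combination of graphs in which two legs have
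been fused into one. Since $t^{\pm a}-1$ is invertible on $V$, (a) follows by
induction on the number of legs.

For (b), suppose $W\ne0$, and consider the graphs with $W(\Gamma)\ne0$ having the
most bridges. If every leg of every cycle of $\Gamma$ were a bridge, $\Gamma$ would
have a tadpole. So we can choose such a $\Gamma$ together with a cycle having a leg
of non-zero class, the cycle being as short as possible. Each fused graph has
either more bridges, or equally many and a shorter cycle of this kind. So $W$
vanishes on the fused graphs, and hence on $\Gamma$, a contradiction.
\eop

Now consider triples $(R,N,\pi)$ of the following kind. First, $R$ is an
orthogonal sum of root structures on the summands of a decomposition
$H=H_1\oplus\dots\oplus H_r$. The form embeds $H$ in the weight lattice $H^*$.
Next, $N$ is a tensor product of fundamental modules, one for each simple factor
of $\g_R$. Finally, $\pi:Y\to H^*$ satisfies $\pi(y+a)=\pi(y)+a$, and its image
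contains the weights of $N$.

Define $w_{R,N,\pi}$ on $H$-graphs in the same way as $z_R$, but with $N$ on the
Wilson loop and the projector onto $N_{\pi(y)}$ on each Wilson edge of class $y$.
Only finitely many triples give a non-zero value on a given graph.

For an irreducible module $N$ with highest weight $\omega$, put
\[
\gamma_N(t)=\sum_\mu(\dim N_\mu)\,t^{\omega-\mu}\,\mu\ \in\ H^*\otimes\Q[U(H)].
\]
Up to a monomial and the substitution $t\mapsto t^{-1}$, this is the gradient of
the character. Write $\gamma_j$ for the vector belonging to the fundamental module
$N_j$. Its term with $t^0$ is the fundamental weight $\omega_j$, and all its other
exponents are sums of positive roots. So the $\gamma_j$ have non-zero determinant,
and every $\phi\in H^*\otimes V$ is uniquely of the form $\sum_j\gamma_j(t)v_j$.
We say that $\phi$ {\it involves} $N_j$ if $v_j\ne0$.

\begin{lemma}\label{expand}
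There are unique $U(H)$-equivariant coefficients $c(R,N,\pi)\in V$ such that on
$H$-graphs
\[
W=\sum w_{R,N,\pi}\,c(R,N,\pi).
\]
\end{lemma}

\pf
By Lemma \ref{rotate}(a) it is enough to consider reduced graphs. A reduced graph
with $r$ legs consists of a Wilson loop of class $y$, joined to edges of classes
$a_i$ in graphs $\Gamma_i$ marked by $H_i$, where $H=H_1\oplus\dots\oplus H_r$. The
order of the legs is immaterial, because a leg attached to a bridge gives zero.

On this graph $w_{R,N,\pi}$ vanishes unless each $H_i$ lies in one factor of $R$.
In particular $R$ has at most $r$ factors. If it has exactly $r$, they are
structures $R_i$ on the $H_i$, and with the usual vertex orientations the value is
\[
\dim N_{\pi(y)}\prod_iz_{R_i}(\Gamma_i)\,\langle\pi(y),a_i\rangle.
\]

Suppose that the coefficients with fewer than $r$ factors have been determined, and
subtract their contribution. Being unique, they are equivariant under the
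stabiliser of $Y$. Fix $y$ and apply Theorem \ref{ADE} to each $H_i$ in turn. This
writes what remains uniquely as
\[
\sum_{R_1,\dots,R_r}\ \prod_iz_{R_i}(\Gamma_i)\
\phi(R_1,\dots,R_r,y)(a_1,\dots,a_r),
\]
with $\phi\in H_1^*\otimes\dots\otimes H_r^*\otimes V$. Expand $\phi$ in the tensor
products of the vectors $\gamma_j$ of the factors. This determines $c(R,N,\pi)$
when $\pi(y)$ is the highest weight of $N$, and $U(H)$ permutes the maps $\pi$
simply transitively.
\eop

By uniqueness, the coefficients are $G$-equivariant as $H$ varies, and replacing
$Y$ by $-Y$ just replaces each module by its dual. We shall mostly use the case
$r=1$. If $\Gamma(a,y)$ denotes a graph $\Gamma$ marked by $H$, with a tadpole of
class $y$ attached to an edge of class $a$, then
\begin{equation}\label{tadpole}
W(\Gamma(a,y))=\sum_Rz_R(\Gamma)\,\phi(R,y)(a),\qquad
\phi(R,y)=\sum_j\gamma_j(t)\,c(R,N_j,\pi_j),
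\end{equation}
where $R$ runs over the root structures on $H$ and $\pi_j(y)=\omega_j$.

Call $H$ a {\it flag} of a root structure $\hat R$ on $L$ if $\hat R$ restricts to
a root structure $R$ on $H$. Equivalently, $H$ is spanned by a system of simple
roots with one end node omitted. The sum of the root spaces $\g_y$, $y\in Y$, is
then a minuscule module $N_j$ of $\g_R$ with $|\omega_j|^2<2$. We call such modules
{\it admissible}. Conversely, a triple $(R,N_j,\pi)$ with $R$ irreducible and $N_j$
admissible comes from a unique $\hat R$: if $\pi(y)=\omega_j$, set
$\langle y,y\rangle=2$ and $\langle y,\cdot\rangle|_H=\omega_j$. With $n=g-1$, the
possibilities are
\[
\begin{array}{lll}
R&N_j&\hat R\\ \hline
A_n&\mbox{standard, or its dual}&A_{n+1}\\
A_n,\ n\ge3&\Lambda^2\mbox{, or its dual}&D_{n+1}\\
A_n,\ 5\le n\le7&\Lambda^3\mbox{, or its dual}&E_{n+1}\\
D_n,\ n\ge4&\mbox{vector (or a spinor, if $n=4$)}&D_{n+1}\\
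D_n,\ 5\le n\le7&\mbox{a spinor}&E_{n+1}\\
E_n,\ n=6,7&\mbox{minuscule}&E_{n+1}.
\end{array}
\]

Write $f(\hat R;H)$ for the coefficient of this triple. If $W=W_f$, then comparing
values on tadpoles shows that $f(\hat R;H)=f(\hat R)$, and that the vectors
$\phi(R,y)$ involve no inadmissible modules. This proves the uniqueness of $f$. For
existence, we must exclude the inadmissible modules and show that $f(\hat R;H)$ does
not depend on $H$.

Most of this comes from graphs with two tadpoles. Let $g\ge4$ and
$L=L_0\oplus\Z x\oplus\Z y$, and fix a root structure $R_0$ on $L_0$. For each
admissible module $N_i$ of $R_0$, let $R^x_i$ be the extension of $R_0$ to
$L_0\oplus\Z x$ in which $x$ is a root of weight $\omega_i$. Using the vectors
$\gamma_j$ of $R_0$, write
\[
\phi(R_i^x,y)|_{L_0}=\sum_j\gamma_j(t)F_{ij},
\]
and set $F_{ij}=0$ if $N_i$ is inadmissible. Define $F'_{ij}$ in the same way with
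$x$ and $y$ exchanged.

\begin{lemma}\label{two}
$F_{ij}=F'_{ji}$.
\end{lemma}

\pf
Attach tadpoles of classes $x$ and $y$ to a graph marked by $L_0$. Evaluate $W$ by
applying eqn.~(\ref{tadpole}) to either tadpole. By uniqueness in rank $g-2$ we may
equate the coefficients of $z_{R_0}$, which gives
\[
\sum_{R'}\langle x,\cdot\rangle_{R'}\otimes\phi(R',y)
=\sum_{R''}\phi(R'',x)\otimes\langle y,\cdot\rangle_{R''}
\quad\mbox{in }L_0^*\otimes L_0^*\otimes V.
\]
Here $R'$ runs over the extensions of $R_0$ to $L_0\oplus\Z x$ having $x$ as a root,
and $R''$ likewise for $y$. For $a\in L_0$ let $s^a$ send $x$ to $x+a$, fixing $L_0$
and $y$. It commutes with $t^b$ for $b\in L_0$. The $R'$ are the structures
$s^{\omega_i-\mu}R_i^x$, with $\mu$ a weight of $N_i$. So the two sides are
$\sum\gamma_i(s)\otimes\gamma_j(t)F_{ij}$ and
$\sum\gamma_i(s)\otimes\gamma_j(t)F'_{ji}$.
\eop

We record a consequence.

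\medskip\noindent
$(*)$ {\it Let $R$ be a root structure on $H$, with a flag $L_0$. Then
$\phi(R,y)|_{L_0}$ involves only admissible modules. It does not involve those
leading to a type of rank $g-1$ on which $\phi$ vanishes identically.}
\medskip

To apply this, note that the restriction of $\gamma_N$ to a subsystem is a sum of
monomials times the vectors $\gamma_{N'}$, one for each non-trivial irreducible
summand $N'$ of the restriction of $N$.

Every fundamental module of $A_3$ is admissible, so $(*)$ says nothing about the
adjoint module of $D_4$. This case needs a separate argument, and it is the only
place where condition (ii) is used.

\begin{lemma}\label{D4}
If $g=5$ and $R$ has type $D_4$, then $\phi(R,y)$ does not involve the adjoint
module.
\end{lemma}

\pf
Fix $y\in Y$, and let $e(R)$ be the coefficient of the adjoint module with
$\pi(y)=0$. We must show that $e=0$.

{\it Step 1: a relation.} Let $P(x)$ denote a bubble inserted in an edge of class
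$y$, its two arcs having classes $x$ and $y-x$. Exchanging the arcs gives
$P(x+y)=P(-x)$. By IHX, $P(x)-P(-x)$ is a tadpole on the edge. A tadpole can be
moved past a bubble, since the edges on both sides have class $y$. So for any basis
$x_1,\dots,x_4$ of $H$, the combination of necklaces obtained by closing up
\[
[P(x_1),P(x_2)]\,P(x_3)\,P(x_4)
\]
is fixed by the transvection $x_1\mapsto x_1+y$. By (i), $W$ vanishes on it.

These necklaces are $H$-graphs with four isolated chords, and we evaluate them by
Lemma \ref{expand}. The commutator vanishes on weight spaces of dimension one. In
rank four the only other weight space that occurs is the Cartan subalgebra in the
adjoint module of $D_4$. If $x$ is a root, $P(x)$ acts there as
$v\mapsto\langle x,v\rangle x$. Writing $A_{ij}=\langle x_i,x_j\rangle_R$, we obtain
\begin{equation}\label{neck}
\sum_RA_{12}A_{34}(A_{23}A_{14}-A_{13}A_{24})\,e(R)=0,
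\end{equation}
summed over the structures of type $D_4$ in which all the $x_i$ are roots.

{\it Step 2: its meaning in rank three.} Fix $x_4$ and the span $J$ of
$x_1,x_2,x_3$. In a non-zero term of (\ref{neck}), $R$ restricts to a root structure
$S$ on $J$. Write the roots of $S$ as $\pm\epsilon_i\pm\epsilon_j$, with
$\epsilon_1,\epsilon_2,\epsilon_3$ orthonormal. Then $R$ is determined by $S$ and
the weight $\mu=\langle x_4,\cdot\rangle\in\{\pm\epsilon_i\}$, and we write
$e(R)=e(S,\mu)$. The roots of $S$ not orthogonal to $\epsilon_i$ form a square $q_i$.
Put
\[
E(S,q_i)=e(S,\epsilon_i)+e(S,-\epsilon_i).
\]

Let $J_0$ be the span of $x_1,x_2$. For a root structure $S_0$ on $J_0$, set
\[
\Omega(S_0)=\sum_S\ \sum_{\mu(x_3)=1}
\big(\nu(x_2)\mu(x_1)-\nu(x_1)\mu(x_2)\big)\,\big(e(S,\mu)+e(S,-\mu)\big),
\]
where $S$ runs over the extensions of $S_0$ having $x_3$ as a root, and
$\nu=\langle x_3,\cdot\rangle_S$. There are two $S_0$ with roots $x_1,x_2$. They have
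opposite values of $A_{12}$ and differ by the transvection $T:x_1\mapsto x_1+x_2$,
which preserves $x_1\wedge x_2$. So (\ref{neck}) reads $(1-T)\Omega(S_0)=0$, whence
$\Omega(S_0)=0$.

The roots of $S$ in the triangular lattice $x_3+J_0$ form a triangle, and the $S$ in
the sum correspond to the six triangles at $x_3$. The two weights with $\mu(x_3)=1$
correspond to the two sides $[x_3,x_3+d]$ of the triangle at $x_3$. The associated
square consists of $\pm x_3$, $\pm(x_3+d)$ and the roots of $S_0$ other than $\pm d$,
so it is the same for both triangles on that side. On $J_0$ we have
$\nu\wedge\mu=\nu\wedge d$, where $\nu$ points from the centre of the triangle to
$x_3$. This has constant magnitude, and its sign records whether the triangle lies to
the left or right of $d$.

For structures $S,S'$ sharing a square $q$, define $b(S,S')=E(S',q)-E(S,q)$. We have
shown that $b$ sums to zero round each such ring of six structures. It also plainly
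sums to zero round the three structures containing a square.

{\it Step 3: integrating $b$.} In Voronoi's decomposition \cite{Vor} of the cone of
positive definite ternary forms, the top cells correspond to the structures $S$. They
are simplicial cones on the six pairs of roots, which we may view as the edges of a
complete graph on four vertices. Two cells share a wall when they have five pairs of
roots, and hence a square, in common. An interior face of codimension two is a
four-cycle, or a triangle with a pendant edge. The cells round these faces form
exactly the rings of three and of six just described. As the cone is simply connected,
there is a function $F$, unique up to a constant, with $b(S,S')=F(S')-F(S)$.

The group $GL(J)$ acts affinely on the set of these $F$. By (i), each elementary matrix
has a unique fixed point, so commuting elementary matrices have the same one. The six
elementary matrices are connected by commutation. Hence $SL(J)$ has a unique fixed point,
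which is then fixed by $GL(J)$. With this choice of $F$,
\[
\Psi(q)=E(S,q)-F(S)
\]
is an equivariant function of the square $q$ alone.

{\it Step 4: conclusion.} For $a\in J$ let $s^a$ send $x_4$ to $x_4+a$, fixing $J$ and $y$.
For a square with relation $a+b+c+d=0$, put
\[
\Delta(q)=(s^a-1)(s^b-1)(s^c-1)(s^d-1),
\]
which is unchanged by reversing all four signs. Given $S$, write formally
$C_i=s^{\epsilon_i}+s^{-\epsilon_i}$. Since $e(S,\mu)=s^{\epsilon_1-\mu}e(S,\epsilon_1)$,
we find that
\[
\Psi(q_i)=C_is^{\epsilon_1}e(S,\epsilon_1)-F(S),\qquad
\Delta(q_i)=\prod_{j\ne i}(C_i-C_j).
\]
The second divided difference of a linear function is zero, so
$\sum_i\Delta(q_i)^{-1}\Psi(q_i)=0$. Condition (ii), applied to $\psi=\Delta^{-1}\Psi$,
gives $\Psi=0$. Then $(C_1-C_2)s^{\epsilon_1}e(S,\epsilon_1)=0$, and so $e=0$.
\eop

In the coordinate calculations below we regard $V$ as a vector space over the fraction
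field of $\Q[U(H)]$, and extend scalars so as to allow fractional powers of $t$.

\begin{lemma}\label{Dn}
If $R$ has type $D_n$, with $n=g-1\ge4$, then $\phi(R,y)$ involves only admissible modules.
\end{lemma}

\pf
We may assume $n\ge5$. Use the standard coordinates $t_1,\dots,t_n$, and put
$C_i=t_i+t_i^{-1}$. The vector character is $\sum C_i$, and the sum and difference of the
spinor characters are $\prod(t_i^{1/2}\pm t_i^{-1/2})$. After multiplying the $i$-th
components by $t_i-t_i^{-1}$, the three gradients become proportional to $(C_i^2-4)_i$ and
$(C_i\mp2)_i$. So $\phi=(\phi_i)$ involves only minuscule modules exactly when
\[
(t_i-t_i^{-1})\phi_i=v_0+C_iv_1+C_i^2v_2\quad\mbox{for all }i,
\]
for some $v_0,v_1,v_2$. By $(*)$, applied to the flags of type $D_{n-1}$, this holds on every
set of $n-1$ indices. Two such sets share at least three indices, and three indices
determine the $v_k$. So it holds for all $n$ indices.

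It remains to exclude the spinors when $n\ge8$. Each spinor contains $\Lambda^4$ once on
restriction to a suitable flag of type $A_{n-1}$, on which the other two minuscule modules do
not contain it. Since $|\omega_4|^2=4(n-4)/n\ge2$, we can apply $(*)$ again.
\eop

\begin{lemma}\label{flags}
If $\hat R$ has type $D_g$ with $g\ge5$, or type $E_g$, then $f(\hat R;H)$ is the same for all
flags of type $D_{g-1}$. If $\hat R$ has type $A_g$ with $g\ge4$, it is the same for all flags,
provided that $\phi$ involves only the standard module and its dual on type $A_{g-1}$.
\end{lemma}

\pf
Let the flag $H$ be obtained by omitting the simple root $\alpha$, with neighbour $\beta$. The
remaining simple roots span a structure $R_0$, of type $D_{g-2}$, $A_{g-2}$, $A_{g-2}$ in the
three cases (with $D_3=A_3$). Put $x=-\beta$ and $y=-\alpha-\beta$. They have the same weight
$\omega_i$ on $R_0$, and $N_i$ is respectively the vector module, $\Lambda^2$, and the standard
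module.

In each case $N_i$ occurs exactly once in the restriction to $R_0$ of the sum of all modules that
$\phi(R_i^x,y)$ can involve, and this occurrence belongs to $\hat R$. (For $E_g$, recall that the two
spinors together restrict to the exterior algebra.) Thus $F_{ii}=f(\hat R;H)$. Likewise
$F'_{ii}=f(\hat R;s_\alpha H)$, where $s_\alpha$ is the reflection in $\alpha$. These are equal by
Lemma \ref{two}, for every choice of simple roots. The Weyl group is transitive on the flags in
question, and is generated by $s_\alpha$ and the stabiliser of $H$, so such moves connect them all.
\eop

\noindent{\bf \underline{Proof of Theorem \ref{ADE}.}}\
Suppose first that $g\le4$. All fundamental modules of $A_{g-1}$ are then admissible. If $\Gamma$ is
an $H$-graph in which the complement of the Wilson loop is connected, only irreducible $R$ contribute
in Lemma \ref{expand}, and so
\begin{equation}\label{small}
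W(\Gamma)=\sum_{\hat R}z_{\hat R}(\Gamma)f(\hat R;H).
\end{equation}
For $g=2$ and $g=3$, take the theta graph and the tetrahedron whose edge classes are the roots of
$\hat R$. The sum has one term, and each flag corresponds to a cycle with connected complement. So
$f(\hat R;H)$ is independent of $H$. Then $W-W_f$ vanishes on tadpoles, and is zero by Lemma
\ref{rotate}(b).

For $g=4$, let $D$ have type $D_4$, with central simple root $b$ and end roots $a$, $x-b$, $y$. Put
$c=-a-b$ and $z=-x-y$, and let $L_0$ be the span of $a,b$. Mark the graph $K_{3,3}$ so that its edges at
three independent vertices have classes $(a,b,c)$, $(x,y,z)$ and $(x+a,y+b,z+c)$. If all nine are roots,
the matrix of products of $x,y,z$ with $a,b,c$ has diagonal entries $-1$, other entries $0$ or $\pm1$,
and zero row and column sums. There are two such matrices, giving $D$ and another structure $D'$ of type
$D_4$. Repeating this with $(-b,-c,-a)$ in place of $(a,b,c)$ gives $D$ and a third structure $D''$. The
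three matrices are
\[
\begin{pmatrix}-1&1&0\\0&-1&1\\1&0&-1\end{pmatrix},\quad
\begin{pmatrix}-1&0&1\\1&-1&0\\0&1&-1\end{pmatrix},\quad
\begin{pmatrix}0&1&-1\\-1&0&1\\1&-1&0\end{pmatrix}.
\]
The weights of $x$ in $D'$ and $D''$ differ by a root of $L_0$, as do those of $y$, and the induced forms on
$L/L_0$ agree. So $D''=\tau D'$ for some $\tau\ne1$ in $U(L_0)$.

Let $\delta=f(\,\cdot\,;L_0\oplus\Z x)-f(\,\cdot\,;L_0\oplus\Z y)$. Applying eqn.~(\ref{small}) with these two
flags gives $\delta(D)=\pm\delta(D')=\pm\delta(D'')$. Also $\delta(D'')=\tau\delta(D')$, so $\delta(D)=0$ by (i).
Thus the three flags of any Dynkin diagram of $D$ have the same coefficient. Their stabilisers generate the
Weyl group, so all flags of $D$ do. After subtracting the resulting $W_f$, the vectors $\phi$ no longer involve
$\Lambda^2$. Lemma \ref{flags} then lets us subtract a $W_f$ of type $A_4$ so that $\phi=0$, and we finish by
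Lemma \ref{rotate}(b).

Now let $g\ge5$ and $n=g-1$. By Lemmas \ref{Dn} and \ref{flags}, we can subtract a $W_f$, supported on the
types $D_g$ and $E_g$, so that $\phi$ vanishes on type $D_n$.

Suppose that $R$ has type $E_n$. By $(*)$, the restriction of $\phi(R,y)$ to any flag $D_{n-1}$ involves only
spinors. Its restriction to $D_3=A_3$ therefore does not involve $\Lambda^2$. This holds for every subsystem
$A_3$ of $R$, as they are all conjugate. The restriction to $D_4\subset D_{n-1}$ involves only the two spinors.
Each of these contains $\Lambda^2$ on some $A_3\subset D_4$ on which the other does not, so neither occurs. Hence
$\phi(R,y)$ vanishes on this $D_4$ and on all its conjugates, and is zero.

Finally suppose that $R$ has type $A_n$. By $(*)$ and the vanishing just proved, the restriction of $\phi(R,y)$ to
each flag involves only the standard module and its dual. In the standard coordinates this says that
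\[
\phi_i=v_0+t_iv_1+t_i^{-1}v_2
\]
on each set of $n$ of the $n+1$ indices. Two such sets share at least three indices, so it holds on all of them.
By Lemma \ref{flags} we can subtract a $W_f$ of type $A_g$, all of whose flags have type $A_n$, so that $\phi$
vanishes on every type. Lemma \ref{rotate}(b) completes the proof.
\eop

\section{Proof of Theorem \ref{almost}}

Condition (i) is elementary. Choose coordinates $p_i$ on $L_0$ and $q_j$ on a complement. An element of $U(L_0)$
acts on polynomials as the exponential of a bilinear form in the commuting operators $q_j$ and
$\partial/\partial p_i$. Exponentials of distinct forms are linearly independent, so a non-zero element of
$\Q[U(L_0)]$ acts as a non-zero power series in these operators. Order exponent vectors first by degree in $p$ and
then lexicographically, and let $q^\alpha\partial^\beta$ be the term of the series with the largest shift of exponents.
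A polynomial whose leading monomial is divisible by $p^\beta$ is not annihilated. Only $O(u^{g-2})$ monomials of degree
$u$ fail to be divisible by $p^\beta$, which gives the bound.

For (ii) we use the following known facts. Let $p$ be an odd prime, and let $\Gamma(p^r)\subset SL_3(\Z)$ be the principal
congruence subgroup, $r\ge1$. Let $\Lambda$ be the algebra of $\Z_p$-valued measures on its $p$-adic closure. Both $\Lambda$
and $\Lambda/p\Lambda$ are Noetherian domains \cite{DDMS}, so $\Lambda$ has a skew field of fractions.

\begin{theorem}[\cite{Ha,Lu}; see also \cite{FL}]\label{rank}
The corank over this skew field of a square matrix with entries in $\Z[\Gamma(p^r)]$ equals the von Neumann dimension of
its $\ell^2$-kernel.
\end{theorem}

Indeed, by the theorems of Harris and L\"uck respectively, both numbers are the limit of the normalised kernel dimensions
on the quotients $\Gamma(p^r)/\Gamma(p^m)$.

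\begin{theorem}[\cite{Mo}]\label{monsky}
The characters of finite order at which the Fourier transform of a non-zero $\Z_p$-valued measure on $\Z_p^d$ vanishes are
contained in a finite union of sets $\{\chi:\chi(m)=\zeta\}$, with $m\in\Z_p^d$ non-zero and $\zeta$ a root of unity.
\end{theorem}

Let $A$ be the incidence operator taking functions on squares in $J=\Z^3$ to functions on root structures. The group $SL_3(\Z)$
is transitive on both sets, with stabilisers of order $24$. On $\Gamma(p^r)$-equivariant functions, $A$ is therefore given by a
square matrix over $\Z[\Gamma(p^r)]$ of size $n=|SL_3(\Z/p^r)|/24$.

\begin{lemma}\label{invert}
This matrix is invertible over the skew field of fractions of $\Lambda$.
\end{lemma}

\pf
Let $\kappa$ be the mass at zero of the spectral measure of $A^*A$ at a square. By Theorem \ref{rank} the corank is $n\kappa$, which
is therefore an integer. For $\Gamma(3)$ and $\Gamma(5)$ we have $n=234$ and $n=15500$. Hence $2\kappa$ is an integer.

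The incidence graph is trivalent. It has no four-cycles, because two squares of a root structure contain all its roots. So the first
two moments of the spectral measure are $3$ and $15$. By the Cauchy--Schwarz inequality $9\le15(1-\kappa)$, that is, $\kappa\le2/5$.
Therefore $\kappa=0$.
\eop

From now on take $p=3$ and $r=2$. Let $S^j$ be the space of homogeneous polynomials of degree $j$ in three variables over $\Q_3$.

\begin{lemma}\label{weyl}
Let $\lambda\in\Lambda$ be non-zero, and let $k_j$ be the dimension of its kernel on $S^j$. Then $\sum_{j\le u}k_j=O(u^2)$.
\end{lemma}

\pf
After pushing $\lambda$ forward by inversion, we may write its action as $Tf(x)=\int f(\gamma x)\,d\lambda(\gamma)$. We first check that
$T\ne0$. Otherwise, for each integral vector $v$ and covector $l$, all moments of the image of $\lambda$ under $\gamma\mapsto l(\gamma v)$
would vanish, and so would this image measure. Regard $\lambda$ as a measure on the additive group of $3\times3$ matrices. Its Fourier
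transform would vanish at all characters $m\mapsto\zeta^{l(mv)}$, with $\zeta$ of $3$-power order. We can choose $l,v$ with $l(mv)\ne0$ for
the finitely many $m$ of Theorem \ref{monsky}, and then $\zeta$ of large order gives a contradiction.

Let $\OO$ be the ring spanned over $\Z_3$ by the operators $x^\alpha(3\partial)^\beta$ with $|\alpha|=|\beta|$. Its reduction modulo $3$ is a
commutative domain, graded by $|\beta|$. By Taylor's formula $\gamma=1+9m$ acts as
\[
\sum_\beta\frac{3^{|\beta|}}{\beta!}\,(mx)^\beta(3\partial)^\beta .
\]
This series converges in the $3$-adic completion of $\OO$, uniformly in $m$. So $T$ lies in the completion. Dividing by a power of $3$, we may
assume that its reduction $\bar T$ is non-zero, with lowest term of degree $d$, say.

The terms with $|\beta|>u$ span the ideal of operators annihilating all polynomials of degree at most $u$. The quotient $\OO_u$ is a lattice in
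$\bigoplus_{j\le u}\End(S^j)$, as the ranks agree. Left multiplication by $T$ on $\OO_u$ thus has a kernel of rank $\sum_{j\le u}k_j\dim S^j$.
This is at most the dimension of the kernel of $\bar T$ on $\OO_u/3\OO_u$. The latter kernel lies in the top $d$ degrees, each of dimension
$O(u^4)$. Hence $\sum_{u/2<j\le u}k_j=O(u^2)$, and summing over dyadic ranges proves the lemma.
\eop

\noindent{\bf \underline{Proof of Theorem \ref{almost}.}}\
Only (ii) remains. By Lemma \ref{invert} there is a matrix $B$ over $\Lambda$ with $BA=3^m\lambda_0I$, where $\lambda_0\notin3\Lambda$. The element
$\lambda_0$ acts on $S^j\otimes(J^*)^{\otimes k}$, viewed as a sum of copies of $S^j$, through a matrix over $\Lambda$ which is independent of $j$. This
matrix is congruent to $\lambda_0I$ modulo $3$, because $\Gamma(9)$ acts trivially on $J^*/3J^*$. It is therefore not a zero divisor, and has a left
multiple $\lambda I$ with $\lambda\ne0$.

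It follows that the solutions of $A\psi=0$ with values in $S^j\otimes(J^*)^{\otimes k}$ form a space of dimension $O(k_j)$, with $k_j$ as in Lemma
\ref{weyl}. As a $GL(J)$-module, $V_u\otimes\Q_3$ is a sum of the $S^j$ with $j\le u$, each with multiplicity $O(u^{g-4})$. The total dimension is thus
$O(u^{g-2})$.
\eop

\section{The weight systems of Lie algebras}

We now relate the $W_f$ to the usual construction. A metric Lie algebra $\g$ and an element $x\in\g$ give a functional on $\PP_{g,u}$, by substituting
$\g$ into the graph and $x$ into every leg. Through the Poincar\'e--Birkhoff--Witt isomorphism of \cite{BN}, these functionals give the weight systems of
the quantum invariants of $\g$.

\begin{theorem}\label{Lie}
For $g\ge2$, the weight systems of the simply-laced simple Lie algebras of rank at most $g$ span a subspace of codimension $O(u^{g-2})$ in $\PP_{g,u}^*$.
Those of the algebras $sl_N$ and $so_{2N}$, for all $N$, span such a subspace if and only if $g\ne6,7,8$.
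\end{theorem}

\pf
Let $R$ be an irreducible simply-laced root system of any rank, with root lattice $Q$, and let $x\in\h$. Decompose each edge of a graph into weight spaces.
This writes the weight system of $(\g_R,x)$ as a sum over homomorphisms $H^1(\Gamma;\Z)\to Q$. Let $w'_{R,x}$ be the contribution of the surjective ones. On a
connected graph, the image of any homomorphism that contributes is the root lattice of an irreducible subsystem. So the weight system of $(\g_R,x)$ is the sum of
the $w'_{R',x}$ over the irreducible subsystems $R'\subseteq R$. By induction on $R$, each $w'_{R,x}$ is in turn a linear combination of weight systems of the
algebras $\g_{R'}$.

If $R$ has rank greater than $g$, then $w'_{R,x}=0$. If it has rank less than $g$, then $w'_{R,x}$ is a polynomial of degree $u$ in fewer than $g$ coordinates of $x$,
so these functionals span a space of dimension $O(u^{g-2})$. If it has rank $g$, the surjections are isomorphisms, and $w'_{R,x}$ is, up to a non-zero constant, the
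$W_f$ with
\[
f(R)=\sum_{\sigma\in\Aut R}(\sigma x)^u .
\]
These elements span $V_u^{\Aut R}$. Both claims now follow from Theorem \ref{main}, since the irreducible subsystems of types $A$ and $D$ again have type $A$ or $D$.
\eop

Explicitly, the constant in eqn.~(\ref{count}) is the sum of those of the following terms which have rank $g$:
\[
\begin{array}{cccccc}
A_g&D_4&D_g\ (g\ge5)&E_6&E_7&E_8\\[4pt]
\dfrac1{(g+1)!}&\dfrac1{576}&\dfrac1{2^{g-1}g!}&\dfrac1{51840}&\dfrac1{1451520}&\dfrac1{348364800}
\end{array}
\]

We can compare Theorem \ref{main} with Kneissler's computations \cite{Kn}. For $g=4$ and $u=2,4,6,8$, the space $\bigoplus_RV_u^{\Aut R}$ has dimensions $2,3,5,8$, which are
exactly those of $\PP_{4,u}$. For $g=5$ it has dimensions $2,4,7,11$, against $2,4,8,12$ for $\PP_{5,u}$. So the map is not always an isomorphism.

Our error terms depend on $g$. The results therefore do not determine the total number of invariants of a given degree, and they say nothing about graphs without legs, which govern
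homology spheres. Nor do they show that $\PP_{g,u}$ vanishes for odd $u$. A natural next question is whether the term of order $u^{g-2}$ is also accounted for by Lie algebras.

\end{document}
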